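\documentclass{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Res}{\mathcal{R}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\un}{\operatorname{un}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Translated Components of Characteristic Varieties of Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

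\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

\noindent Let $X$ be the complement of a complex hyperplane arrangement, and let $\L_\rho$ be the rank one local system on $X$ with monodromy $\rho$. A long-standing problem asks whether the dimension of $H^1(X,\L_\rho)$ is determined by the intersection poset. In this paper, we prove that it is, for every character $\rho$ whose image is not virtually cyclic. For the same characters, we compute the Malcev completion of $\pi_1(X,x_0)$ relative to $\rho$ from the poset. Both results follow from one structure theorem: a translated component of the first characteristic variety has dimension at most one.

\subsection{Translated Components}

\noindent Let $\T = H^1(X,\C^*)$. For $m \geq 1$, the $m$-th {\em characteristic variety} in degree one is
$$
\V^1_m(X) = \{\rho \in \T \colon \dim H^1(X,\L_\rho) \geq m\}.
$$
It is a finite union of torsion translates of subtori \cite{Arapura,ACM}. The irreducible components that contain the trivial character can be read off from the Orlik-Solomon algebra \cite{CS,LY}. The other components are called {\em translated}. They are the whole difficulty in the problem above; see \cite{Suciu26} for a recent account.

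Suciu \cite{Suciu} found the first translated component of positive dimension, and Cohen \cite{Cohen} found an infinite family. Dimca \cite{Dimca1,Dimca2} showed that such components come from multiple fibers of pencils. The examples of Suciu and Cohen are curves, and the question of which dimensions can occur has remained open (see \cite[Section 6]{Macinic}). Our main theorem answers it.

\begin{theorem}
\label{Main}
Let $X$ be the complement of a complex hyperplane arrangement, and let $m \geq 1$. Every irreducible component of $\V^1_m(X)$ of dimension at least two contains the trivial character.
\end{theorem}

Suciu's example shows that the bound is sharp. The theorem is special to hyperplanes. Removing $k$ smooth conics from a pencil that contains a double line gives a plane curve complement with a translated component of dimension $k-1$.

\subsection{When $H^1(X,\L_\rho)$ is Combinatorially Determined}

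\noindent Let $A^\bullet$ be the complex Orlik-Solomon algebra. A {\em resonance component} is a positive-dimensional irreducible component of
$$
\Res(X) = \{\omega \in A^1 \colon H^1(A^\bullet,\omega) \neq 0\}.
$$
Each resonance component $W$ is a vector subspace of $A^1 = H^1(X,\C)$, and $\T_W = \exp W$ is a subtorus of $\T$. These subtori depend only on the intersection poset.

Define the {\em rank} of a character to be the rank of its image, which is a finitely generated subgroup of $\C^*$. Thus, $\rho$ has rank at least two exactly when two of its local monodromies are multiplicatively independent.

\begin{theorem}
\label{Formula}
If $\rho \in \T$ has rank at least two, then $\rho$ lies in $\T_W$ for at most one resonance component $W$, and
$$
\dim H^1(X,\L_\rho) =
\begin{cases}
\dim W - 1 & \text{if $\rho \in \T_W$,}\\
0 & \text{if $\rho$ lies in no $\T_W$.}
\end{cases}
$$
\end{theorem}

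No nonresonance or admissibility condition is imposed on $\rho$. For an arrangement of lines, the Euler characteristic then gives all Betti numbers of $\L_\rho$.

\subsection{Pencils with Three Completely Reducible Members}

\noindent A plane curve is {\em completely reducible} if all of its components are lines. Falk and Yuzvinsky \cite{FY} showed that the nonlocal resonance components correspond to pencils with at least three completely reducible members, and they described these pencils combinatorially as {\em multinets}. Pereira and Yuzvinsky \cite{PY} and Yuzvinsky \cite{Yuz} bounded the number of completely reducible members. For Theorem \ref{Main}, we need to control the other members, whose components may have any degree.

\begin{theorem}
\label{Pencil}
Consider a pencil of curves in $\P^2$ that has no fixed component and does not consist of unions of lines through one point. Suppose that three of its members are completely reducible.
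\begin{enumerate}
\item If any other member has a multiple component, then it also has a component of multiplicity one and degree at least two.
\item There is a base point at which every member is smooth.
\end{enumerate}
\end{theorem}

Part (2) says that every multinet whose multiplicities have no common factor has a base point of multiplicity one. We apply it to the monodromy of the Milnor fiber in Section \ref{Applications}.

\subsection{An Inequality for Binary Forms}

\noindent To prove Theorem \ref{Pencil}, we choose a Hermitian metric in which the lines are balanced, and we sum the squared cosines of the angles between lines in different members. Balancing bounds this sum from above. Balanced metrics go back to Kempf and Ness \cite{KN} and Barthe \cite{Barthe}. They have been applied to incidence problems by Dvir and Hu \cite{DH}, among others, and to Hirzebruch's inequality for arrangements by de Borbon and Panov \cite{dBP}.

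The lower bound is local at the base points. The difficulty is that the multiple components of the fourth member need not be lines, so they do not appear in the sum. The next theorem makes up for their absence. A Hermitian metric identifies $\P^1$ with the unit sphere in $\R^3$. The {\em center} $c(\Phi)$ of a nonzero binary form $\Phi$ is the center of mass of its linear factors, counted with multiplicity.

\begin{theorem}
\label{Local}
Let $\Phi_1$, $\Phi_2$, and $\Phi_3$ be nonzero binary forms of degree $n \geq 2$ such that $\Phi_1 + \Phi_2 + \Phi_3 = 0$. Then their centers satisfy
$$
c_1\cdot c_2 + c_1 \cdot c_3 + c_2 \cdot c_3 \, \geq \, -1.
$$
Equality holds if and only if two of the forms are $n$-th powers of orthogonal linear forms.
\end{theorem}

For three arbitrary vectors in the unit ball, the minimum of the left side is $-3/2$, and this value is attained when $n = 1$. The argument needs the exact constant $-1$.

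\subsection{Relative Malcev Completion}

\noindent Let $\Sc_\rho$ be the Malcev completion of $\pi_1(X,x_0)$ relative to $\rho$. Narkawicz \cite{Nark} asked whether $\Sc_\rho$ is combinatorially determined. He proved that it is for general $\rho$ in any subtorus that contains the trivial character.

\begin{theorem}
\label{Malcev}
If $\rho \in \T$ has rank at least two, then the isomorphism class of $\Sc_\rho$ is combinatorially determined. In particular, this holds for general $\rho$ in every irreducible subvariety of $\T$ of dimension at least two.
\end{theorem}

An explicit description of $\Sc_\rho$ is given in Theorem \ref{Explicit}.

\subsection{What Remains Open}

\noindent We do not settle the combinatorial problem completely. Theorem \ref{Main} reduces it to two cases, the translated curves and the isolated torsion points. We do not know whether either of these is determined by the intersection poset.

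\section{Notation and Conventions}
\label{Notation}

We write $\pi = \pi_1(X,x_0)$. An isomorphism of intersection posets identifies the Orlik-Solomon algebras and the character tori of two arrangements. An invariant of the pair $(X,\rho)$ is {\em combinatorially determined} if these identifications preserve it. A property holds for {\em general} $\rho \in Y$ if it holds outside countably many proper subvarieties of $Y$.

By the Zariski-Lefschetz theorem, $\pi$ is unchanged when $X$ is replaced by a generic plane section. It is also unchanged when $X$ is replaced by $X \times \C$. Neither operation changes the varieties $\V_m^1(X)$, the resonance components, the holonomy Lie algebra, or the groups $\Sc_\rho$. After adding the line at infinity, we therefore assume throughout that $X$ is the complement of a nonempty arrangement of lines in $\P^2$.

We identify a plane curve with its defining form. Hermitian norms are written $\|\cdot\|$. The Euclidean norm and inner product on $\R^3$ and $\R^4$ are written $|x|$ and $x \cdot y$. The average of a family $x_1,\dots,x_n$ is written $\E[x]$.

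\section{Characteristic Varieties and Maps to Curves}

\noindent This section states the known results on characteristic varieties that we use.

\subsection{The Components of $\V_m^1(X)$}

\noindent An {\em admissible map} is a surjective morphism $f \colon X \to \Sigma$ onto a smooth curve whose general fiber is connected. A fiber of $f$ is {\em multiple} if the multiplicities of its components have a common divisor greater than one.

\begin{theorem}[Arapura \cite{Arapura}; Dimca \cite{Dimca1}; Artal, Cogolludo, and Matei \cite{ACM}]
\label{Structure}
Let $Z$ be an irreducible component of $\V_m^1(X)$, where $m \geq 1$. If $\dim Z = 0$, then $Z$ is a torsion point. If $\dim Z > 0$, then there is an admissible map $f \colon X \to \Sigma$ such that $Z$ is a torsion translate of $f^*H^1(\Sigma,\C^*)$. If this map has no multiple fiber, then $Z = f^*H^1(\Sigma,\C^*)$. \qed
\end{theorem}

Since $X$ is rational, $\Sigma$ is the complement of $k$ points in $\P^1$, and $\dim Z = k-1$.

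\subsection{Resonance Components}

\begin{theorem}[Cohen and Suciu \cite{CS}; Libgober and Yuzvinsky \cite{LY}]
\label{Resonance}
Distinct resonance components meet only at $0$. The positive-dimensional components of $\V_m^1(X)$ that contain the trivial character are exactly the subtori $\T_W$ with $\dim W > m$. \qed
\end{theorem}

In particular, $\T_W \cap \T_{W'}$ is a finite group when $W \neq W'$.

\section{The Centers of Three Dependent Forms}
\label{SectionLocal}

\noindent In this section, we prove Theorem \ref{Local}. We write one form as the determinant of a matrix built from the factors of the other two, and we triangularize this matrix. The resulting upper bounds are incompatible with the lower bounds that hold when the theorem fails.

\subsection{Notation}
\label{LocalNotation}

\noindent Let $V$ be a two-dimensional Hermitian vector space, whose elements we call linear forms. In orthonormal coordinates, define for nonzero $\ell = (\xi,\eta)$
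$$
b(\ell) = \frac{1}{\|\ell\|^2}\bigl(2\operatorname{Re}(\xi\bar\eta),\, 2\operatorname{Im}(\xi\bar\eta),\, |\xi|^2 - |\eta|^2\bigr).
$$
This identifies $\P(V)$ with the unit sphere, and
\begin{equation}
\label{Bloch}
\frac{|\langle \ell,\ell'\rangle|^2}{\|\ell\|^2\|\ell'\|^2} = \frac{1 + b(\ell)\cdot b(\ell')}{2}.
\end{equation}
If $|y| \leq 1$, then $\ell \mapsto \|\ell\|^2(1 + y \cdot b(\ell))$ is a positive semidefinite Hermitian form on $V$.

For a nonzero form $\Phi = \ell_1\cdots\ell_n$, set $b_\nu = b(\ell_\nu)$ and
$$
a(\Phi) = \Bigl(\prod_\nu \|\ell_\nu\|^2\Bigr)^{1/n}, \qquad c(\Phi) = \E[b], \qquad \delta(\Phi) = 1 - |c(\Phi)|^2.
$$
These do not depend on the factorization. We have $\delta = \E[\,|b - c|^2\,]$, so $\delta(\Phi) = 0$ if and only if $\Phi$ is an $n$-th power.

Fix $\Phi_1$, $\Phi_2$, and $\Phi_3$ as in Theorem \ref{Local}, with invariants $a_i$, $c_i$, and $\delta_i$. Throughout this section, $\{i,j,k\} = \{1,2,3\}$. Define
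$$
s_i = a_j + a_k, \qquad \gamma_i = s_i - a_i, \qquad g_i = \frac{1 + c_j\cdot c_k}{2}, \qquad z_i = a_jc_j + a_kc_k - s_ic_i.
$$
Each $g_i$ is nonnegative. The quantity to be estimated is
$$
Q = 1 + c_1\cdot c_2 + c_1 \cdot c_3 + c_2 \cdot c_3 = 2(g_1 + g_2 + g_3 - 1).
$$

\subsection{A Determinantal Representation}

\begin{lemma}
\label{Weights}
Fix $i$, and let $b_1,\dots,b_n$ be the unit vectors attached to the factors of $\Phi_i$. There are real numbers $0 < w_\nu \leq v_\nu$, for $\nu = 1,\dots,n$, with the following properties.
\begin{enumerate}
\item $\E[\log w] = \log a_i$.
\item $\E[w(1 + y\cdot b)] \leq s_i + y \cdot (a_jc_j + a_kc_k)$ whenever $|y| \leq 1$.
\item $\E[v] = s_i$, and $v_\nu \leq 2s_i$ for all $\nu$.
\item If $n \geq 3$, then $\E[(v - s_i)^2] \leq 2a_ja_kg_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Phi_j = \prod_\nu \ell'_\nu$ and $\Phi_k = (-1)^{n-1}\prod_\nu \ell''_\nu$, where $\|\ell'_\nu\|^2 = a_j$ and $\|\ell''_\nu\|^2 = a_k$ for all $\nu$. By (\ref{Bloch}), the average of $\E[\,|\langle \ell',\ell''\rangle|^2\,]$ over all orderings of the $\ell''_\nu$ is $a_ja_kg_i$. Choose an ordering for which
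\begin{equation}
\label{Ordering}
\E[\,|\langle \ell',\ell''\rangle|^2\,] \leq a_ja_kg_i.
\end{equation}

Let $M$ be the $n$ by $n$ matrix of linear forms whose $\nu$-th column has $\ell'_\nu$ in row $\nu$, has $\ell''_\nu$ in row $\nu+1$, and is zero elsewhere. Indices are taken modulo $n$. The two rows are distinct because $n \geq 2$. Only two permutations contribute to the determinant, so $\det M = \Phi_j + \Phi_k = -\Phi_i$.

Since $\dim V = 2$, the matrix $M$ is a pair of complex matrices. By the generalized Schur decomposition \cite[Theorem 7.7.1]{GVL}, there are unitary matrices $U$ and $U'$ such that $UMU' = (t_{\nu\mu})$ is upper triangular. The product of the $t_{\nu\nu}$ is $\Phi_i$ times a constant of modulus one. Number the factors of $\Phi_i$ so that $b_\nu = b(t_{\nu\nu})$, and set
$$
w_\nu = \|t_{\nu\nu}\|^2, \qquad v_\nu = \sum_\mu \|t_{\nu\mu}\|^2.
$$
Then (1) holds.

The sum of the values of a Hermitian form over the entries of a matrix is unchanged by unitary row and column operations. Apply this to $\|\ell\|^2(1 + y\cdot b(\ell))$, and discard the nonnegative terms that come from the $t_{\nu\mu}$ with $\nu < \mu$. This proves (2).

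The Gram matrix of the rows of $M$ is $s_iI + N$. Here, $N$ is Hermitian with zero diagonal, and column $\nu$ of $M$ contributes $\langle \ell'_\nu,\ell''_\nu\rangle$ and its conjugate to $N$ in positions $(\nu,\nu+1)$ and $(\nu+1,\nu)$. The numbers $v_\nu - s_i$ are the diagonal entries of a unitary conjugate of $N$, so their sum is zero. The absolute values in each row of $N$ sum to at most $2\sqrt{a_ja_k} \leq s_i$. Hence $N$ has operator norm at most $s_i$, and (3) follows. If $n \geq 3$, then the $2n$ positions above are distinct. Thus,
$$
\sum_\nu (v_\nu - s_i)^2 \leq \tr N^2 = 2\sum_\nu |\langle \ell'_\nu,\ell''_\nu\rangle|^2,
$$
and (4) follows from (\ref{Ordering}).
\end{proof}

\subsection{Upper Bounds}

\noindent Set $\kappa = 1$ if $n = 2$, and $\kappa = 1 + \frac{1}{2}\log 2$ if $n \geq 3$.

\begin{lemma}
\label{Upper}
For each $i$, we have $\gamma_i \geq 0$ and
\begin{equation}
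\label{U1}
2a_i \leq 2a_jg_k + 2a_kg_j + \kappa\, a_i\delta_i.
\end{equation}
If $n \geq 3$, then we also have
\begin{equation}
\label{U2}
|z_i| \leq 2\gamma_i + \frac{a_i}{s_i}\sqrt{2a_ja_kg_i\delta_i}.
\end{equation}
\end{lemma}

\begin{proof}
We omit the index $i$. By Lemma \ref{Weights}(1), $a \leq \E[w]$. Part (2) with $y = 0$ then gives $\gamma \geq 0$.

Suppose that $n = 2$. Then $c \cdot b_1 = c \cdot b_2 = |c|^2$. Part (2) with $y = c$ gives
$$
a(1 + |c|^2) \leq a_j(1 + c\cdot c_j) + a_k(1 + c \cdot c_k) = 2a_jg_k + 2a_kg_j,
$$
which is (\ref{U1}).

Suppose that $n \geq 3$, and let $y$ be a unit vector. We have $w_\nu \geq a + a\log(w_\nu/a)$ and $\E[\log(w/a)] = 0$. Therefore,
$$
\E[w(1 + y\cdot b)] \geq a(1 + y \cdot c) - \E[(1 - y\cdot b)\, a\log(w/a)].
$$
Moreover, $a \log(w_\nu/a) \leq a\log(s/a) + a\log(v_\nu/s) \leq \gamma + a\log(v_\nu/s)$. Substituting this and using Lemma \ref{Weights}(2), we obtain
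\begin{equation}
\label{Basic}
-y \cdot z \leq 2\gamma + a\,\E[(1 - y\cdot b)\log(v/s)].
\end{equation}

To prove (\ref{U2}), use $\log(v_\nu/s) \leq (v_\nu - s)/s$. Since $\E[v - s] = 0$, the Cauchy-Schwarz inequality and Lemma \ref{Weights}(4) give
$$
\E[(1 - y\cdot b)(v-s)] = \E[\,y\cdot(c - b)\,(v-s)] \leq \sqrt{2a_ja_kg\,\delta}.
$$
Now take the maximum over $y$ in (\ref{Basic}).

To prove (\ref{U1}), use $\log(v_\nu/s) \leq \log 2$. Choose $y$ with $c = |c|\,y$, and multiply (\ref{Basic}) by $|c|$. This gives
$$
-c\cdot z \leq 2\gamma|c| + a|c|(1 - |c|)\log 2 \leq \gamma(1 + |c|^2) + \tfrac{1}{2}a\delta\log 2.
$$
The left side is $s(1 + |c|^2) - 2a_jg_k - 2a_kg_j$. Since $s - \gamma = a$ and $1 + |c|^2 = 2 - \delta$, the result follows.
\end{proof}

\subsection{Lower Bounds}

\begin{lemma}
\label{Lower}
Suppose that $Q \leq 0$ and $g_i > 0$. Then
\begin{equation}
\label{L1}
|z_i|^2 \geq 16\,a_ja_kg_i
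\end{equation}
and
\begin{equation}
\label{L2}
|z_i|^2 \geq 4s_i(a_j\delta_k + a_k\delta_j).
\end{equation}
\end{lemma}

\begin{proof}
Set $y = c_j + c_k$ and $x = |y|$. Since $Q = 2g_i + y \cdot c_i$, we have $y \cdot c_i \leq -2g_i$. In particular, $x > 0$. Direct computation gives $y \cdot c_j = 2g_i - \delta_j$ and $x^2 = 4g_i - \delta_j - \delta_k$. Hence $y\cdot(c_j - c_i) \geq x^2 + \delta_k$, and similarly $y \cdot (c_k - c_i) \geq x^2 + \delta_j$. It follows that
$$
|z_i| \geq \frac{y\cdot z_i}{x} \geq \frac{a_j(x^2 + \delta_k)}{x} + \frac{a_k(x^2 + \delta_j)}{x} = s_ix + \frac{a_j\delta_k + a_k\delta_j}{x}.
$$
Apply the inequality of arithmetic and geometric means to each of the last two expressions. The second gives (\ref{L2}). The first gives (\ref{L1}), because
$$
(x^2 + \delta_j)(x^2 + \delta_k) \geq x^2(x^2 + \delta_j + \delta_k) = 4g_ix^2. \qedhere
$$
\end{proof}

\subsection{Proof of the Inequality}

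\begin{proof}[Proof of Theorem \ref{Local}]
We have $g_i = 0$ if and only if $c_j$ and $c_k$ are opposite unit vectors. This says that $\Phi_j$ and $\Phi_k$ are powers of orthogonal linear forms, and it implies that $Q = 0$. It therefore suffices to derive a contradiction from the assumption that $Q \leq 0$ and that every $g_i$ is positive.

\medskip

\noindent {\em The case $n = 2$.} Set $h_i = a_i(1,c_i) \in \R^4$. Multiplying (\ref{U1}) by $a_i$ gives $|h_i|^2 \leq h_i \cdot h_j + h_i \cdot h_k$. The sum of these three inequalities implies that, for each $i$,
$$
|h_j + h_k - h_i|^2 \leq 4\,h_j \cdot h_k = 8\,a_ja_kg_i.
$$
Now $h_j + h_k - h_i = (\gamma_i,\, z_i + \gamma_ic_i)$. By (\ref{L1}) and the Cauchy-Schwarz inequality,
$$
16\,a_ja_kg_i \leq |z_i|^2 \leq \bigl(|z_i + \gamma_ic_i| + \gamma_i|c_i|\bigr)^2 \leq 8\,a_ja_kg_i\,(1 + |c_i|^2).
$$
Thus, $|c_i| = 1$ for each $i$, and all three forms are squares. The squares of three pairwise nonproportional linear forms are linearly independent. Hence two of the $\Phi_i$ are proportional, and so all three are. Then $Q = 4$, a contradiction.

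\medskip

\noindent {\em The case $n \geq 3$.} Set $\epsilon = 1/\sqrt{8}$ and $r_i = |z_i|$. By (\ref{L1}), we have $r_i > 0$ and $\sqrt{2a_ja_kg_i} \leq \epsilon r_i$. Thus, (\ref{U2}) gives
\begin{equation}
\label{Combined}
r_i\Bigl(1 - \epsilon\,\frac{a_i}{s_i}\sqrt{\delta_i}\Bigr) \leq 2\gamma_i.
\end{equation}
Since $a_i \leq s_i$, it follows that $\gamma_i > 0$.

Renumber the forms and multiply them by a common constant, so that $a_2 \leq a_1 \leq a_3$ and $a_1 + a_2 = 1$. Write
$$
a_1 = \alpha, \qquad a_2 = \beta, \qquad a_3 = 1 - \gamma.
$$
Then $\gamma = \gamma_3$, and $0 < \gamma \leq \beta \leq \frac{1}{2} \leq \alpha$. Set
$$
u = \sqrt{\gamma/\beta} \in (0,1], \qquad \Theta = \epsilon(1-\gamma)\sqrt{\delta_3}.
$$
For $i = 3$, the inequality (\ref{Combined}) reads
\begin{equation}
\label{Third}
r_3(1 - \Theta) \leq 2\gamma.
\end{equation}

We first bound $\Theta$ from below. Add the inequalities (\ref{U1}) for $i = 1$ and $i = 2$, and use $g_1 + g_2 \leq 1 - g_3$. The result is
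$$
2\gamma \leq 2\gamma g_3 + \kappa(\alpha\delta_1 + \beta\delta_2).
$$
By (\ref{L1}), $\gamma g_3 \leq \beta g_3 \leq r_3^2/(16\alpha) \leq r_3^2/8$. By (\ref{L2}),
$$
\beta(\alpha\delta_1 + \beta\delta_2) \leq \alpha(\beta\delta_1 + \alpha\delta_2) \leq \alpha r_3^2/4.
$$
Therefore, $8\beta\gamma \leq (\beta + \kappa\alpha)r_3^2 \leq \kappa r_3^2$. Together with (\ref{Third}), this gives $(1-\Theta)^2 \leq \kappa u^2/2$. Since $\sqrt{\kappa/2} < 0.821$, we have
\begin{equation}
\label{ThetaLower}
1 \leq \Theta + 0.821\,u.
\end{equation}

We now bound $\Theta$ from above. We use the estimates $\epsilon < 0.354$ and
$$
(1-t)\sqrt{t} \leq \frac{2}{3\sqrt{3}} < 0.385 \qquad (0 \leq t \leq 1).
$$
Clearly $\Theta \leq \epsilon$. By (\ref{L2}) and (\ref{Third}), $2\sqrt{\beta\delta_1} \leq r_3 \leq 2\beta/(1-\epsilon)$. Hence
$$
\alpha\sqrt{\delta_1} \leq \frac{(1-\beta)\sqrt{\beta}}{1 - \epsilon} < 0.6.
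$$
Next, take $i = 1$. We have $s_1 = \beta + a_3 \geq 1$ and $\gamma_1 = 2\beta - \gamma = (2 - u^2)\beta$. The factor in parentheses in (\ref{Combined}) is at least $1 - 0.6\,\epsilon > 0.787$, and (\ref{L2}) gives $r_1 \geq 2\sqrt{\beta\delta_3}$. Thus,
$$
0.787\sqrt{\delta_3} \leq (2 - u^2)\sqrt{\beta} = \frac{2-u^2}{u}\sqrt{\gamma},
$$
and consequently
\begin{equation}
\label{ThetaUpper}
\Theta \leq \frac{0.354 \cdot 0.385}{0.787}\cdot\frac{2-u^2}{u} \leq 0.174\,\frac{2-u^2}{u}.
\end{equation}

If $u \leq 0.78$, then $\Theta + 0.821\,u < 0.354 + 0.641 < 1$. If $0.78 \leq u \leq 1$, then (\ref{ThetaUpper}) gives
$$
\Theta + 0.821\,u \leq \frac{0.348}{u} + 0.647\,u.
$$
The right side is convex in $u$. It is less than $0.96$ at $u = 0.78$, and it equals $0.995$ at $u = 1$. In both cases, (\ref{ThetaLower}) fails. This completes the proof.
\end{proof}

\section{Pencils of Plane Curves}
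\label{SectionPencil}

\noindent In this section, we deduce Theorem \ref{Pencil} from Theorem \ref{Local}. Fix a pencil of degree $d$ that satisfies its hypotheses. Scale the three completely reducible members so that $F_1 + F_2 + F_3 = 0$. A point that lies on two members is a base point, and no line lies in two members.

\subsection{Base Points}

\noindent Let $p$ be a base point, and let $V_p$ be the two-dimensional space of linear forms that vanish at $p$. Choose a linear form $\ell_0 \notin V_p$. If a form $F$ has multiplicity $n$ at $p$, then its {\em leading form} is the coefficient in $\operatorname{Sym}^n V_p$ of the highest power of $\ell_0$ that occurs in $F$. The leading form of a product is the product of the leading forms.

\begin{lemma}
\label{BasePoints}
All members have the same multiplicity $n_p$ at $p$, and the map that sends a member to its leading form is linear. Moreover, $n_p \leq d/2$.
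\end{lemma}

\begin{proof}
Up to a constant, the leading form of $F_i$ is the product of its linear factors that vanish at $p$. Thus, the three leading forms are nonconstant and pairwise coprime. Since $F_1 + F_2 + F_3 = 0$, the least of the three multiplicities is attained at least twice. If it were attained exactly twice, two leading forms would be proportional. Hence the multiplicities are equal. The leading forms of $F_1$ and $F_2$ are linearly independent, and the first two assertions follow.

Set $h = d - n_p$. Then $h > 0$, since otherwise every member would be a union of lines through $p$. For a base point $q \neq p$, let $h_{i,q}$ be the total multiplicity of the lines of $F_i$ that contain $q$ but not $p$. Counting pairs of lines that miss $p$ gives $\sum_{q \neq p} h_{i,q}h_{j,q} = h^2$ for $i \neq j$. The line through $p$ and $q$ lies in at most one member, so at least two of the three numbers $h_{i,q}$ equal $n_q$. Counting all pairs of lines in $F_1$ and $F_2$ gives $\sum_q n_q^2 = d^2$. Therefore,
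$$
h(2d - h) = d^2 - n_p^2 = \sum_{q \neq p} n_q^2 \leq 3h^2.
$$
Thus, $h \geq d/2$.
\end{proof}

\subsection{Balanced Metrics}

\noindent Given a Hermitian metric on the space of linear forms on $\C^3$ and a line $K = \{\ell_K = 0\}$, let $P_K$ be the orthogonal projection onto $\C\ell_K$. The following lemma is standard \cite{KN,Barthe}. We recall its proof.

\begin{lemma}
\label{Balance}
Suppose that finitely many lines $K$ have weights $\mu_K > 0$, with sum $\mu$. Suppose that each line has weight less than $\mu/3$, and that the lines through each point have total weight less than $2\mu/3$. Then there is a Hermitian metric for which $\sum_K \mu_KP_K$ is scalar.
\end{lemma}

\begin{proof}
Consider $\psi = \sum_K \mu_K\log\|\ell_K\|^2$ on the symmetric space of metrics of determinant one. In a suitable basis, a geodesic ray has the form $\sum_\nu e^{t\lambda_\nu}|x_\nu|^2$, where $\lambda_1 \leq \lambda_2 \leq \lambda_3$ have sum zero and are not all zero. The function $\psi$ is convex along the ray. Its limiting slope is
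$$
\lambda_3\mu - (\lambda_3 - \lambda_2)\mu^{(2)} - (\lambda_2 - \lambda_1)\mu^{(1)},
$$
where $\mu^{(\nu)}$ is the total weight of the $\ell_K$ in the span of the first $\nu$ basis vectors. This is positive, since $\mu^{(\nu)} < \nu\mu/3$. Hence $\psi$ attains a minimum. At a minimum, $\sum_K \mu_KP_K$ is orthogonal to every traceless Hermitian operator.
\end{proof}

\subsection{The Global Inequality}

\noindent Let $\Lambda$ be either $1$ or a product of linear forms that divides a fourth member $F_4$. Let $e$ be its degree, and let $e_p$ be its multiplicity at the base point $p$. Then $e_p \leq \min(n_p,e)$.

Give each line its multiplicity $\mu_K$ in $F_1F_2F_3\Lambda$. The total weight is $\mu = 3d + e$. We check the hypotheses of Lemma \ref{Balance}. Each of these lines contains a base point, so its weight is at most $d/2 < \mu/3$. A point that is not a base point lies on only one member, so it has weight at most $d$. A base point has weight
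$$
3n_p + e_p \leq 3n_p + \tfrac{1}{3}n_p + \tfrac{2}{3}e \leq \tfrac{5}{3}d + \tfrac{2}{3}e < \tfrac{2}{3}\mu.
$$
Fix a metric given by the lemma.

Let $T_1$, $T_2$, $T_3$, and $T_4$ be the sums of the operators $\mu_KP_K$ over the lines of $F_1$, $F_2$, $F_3$, and $\Lambda$, respectively. Define a symmetric bilinear form on Hermitian operators by
$$
B(T,T') = \tr(TT') - \tfrac{1}{3}\tr T\,\tr T'.
$$
It is positive semidefinite, and its kernel consists of the scalars.

The metric restricts to each $V_p$. Let $c_{1,p}$, $c_{2,p}$, $c_{3,p}$, and $c_{4,p}$ be the centers of the leading forms of $F_1$, $F_2$, $F_3$, and $\Lambda$ at $p$, with $c_{4,p} = 0$ if $e_p = 0$. Set
$$
Q_p = 1 + \sum_{1 \leq i<j\leq 3} c_{i,p}\cdot c_{j,p}, \qquad Q'_p = 2 + \sum_{1 \leq i<j \leq 4} c_{i,p}\cdot c_{j,p}.
$$
Note that
\begin{equation}
\label{Four}
2Q'_p = \Bigl|\sum_{i=1}^4 c_{i,p}\Bigr|^2 + \sum_{i=1}^4 \bigl(1 - |c_{i,p}|^2\bigr) \geq 0.
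\end{equation}

\begin{proposition}
\label{Global}
We have
$$
\sum_p n_p\bigl((n_p - e_p)\,Q_p + e_p\,Q'_p\bigr) = -\sum_{i=1}^4 B(T_i,T_i) \leq 0,
$$
where the sum on the left is taken over the base points.
\end{proposition}

\begin{proof}
Since $T_1 + T_2 + T_3 + T_4$ is scalar, $-\sum_i B(T_i,T_i) = 2\sum_{i<j}B(T_i,T_j)$. Two lines $K$ and $K'$ in different members meet at exactly one point $p$, which is a base point. By (\ref{Bloch}), applied in $V_p$,
$$
2B(P_K,P_{K'}) = \tfrac{1}{3} + b(\ell_K)\cdot b(\ell_{K'}).
$$
The pairs that meet at $p$ therefore contribute
$$
n_p^2\sum_{1 \leq i<j\leq 3}\bigl(\tfrac{1}{3} + c_{i,p}\cdot c_{j,p}\bigr) + n_pe_p\sum_{i=1}^3\bigl(\tfrac{1}{3} + c_{i,p}\cdot c_{4,p}\bigr)
$$
to $2\sum_{i<j}B(T_i,T_j)$. This equals $n_p^2Q_p + n_pe_p(Q'_p - Q_p)$.
\end{proof}

\begin{example}
Consider the pencil that contains $x^2(y^2 - z^2)$, $y^2(z^2 - x^2)$, and $z^2(x^2-y^2)$, with $\Lambda = 1$. The standard metric is balanced. Three base points have $n_p = 2$ and $Q_p = 0$, and four have $n_p = 1$ and $Q_p = -\frac{1}{2}$. Each of $T_1$, $T_2$, and $T_3$ has eigenvalues $2,1,1$. Both sides of the identity equal $-2$. Thus, the equality case of Theorem \ref{Local} occurs at base points of pencils.
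\end{example}

\subsection{Multiple Components and Simple Base Points}

\begin{proof}[Proof of Theorem \ref{Pencil}]
(1) Suppose that a fourth member $F_4$ has a multiple component, and that all of its components of multiplicity one are lines. Let $\Lambda$ be the product of these lines, and write $F_4 = \Lambda R$. Then $R$ is nonconstant, and each of its irreducible factors is repeated.

Let $p$ be a base point with $e_p < n_p$. Then $R$ vanishes at $p$, so the leading form of $F_4$ has a repeated factor. In particular, $n_p \geq 2$. We claim that $Q_p > 0$. Otherwise, Theorem \ref{Local} shows that two of the leading forms of $F_1$, $F_2$, and $F_3$ are $\ell^{n_p}$ and $\ell'^{\,n_p}$, where $\ell$ and $\ell'$ are independent. By Lemma \ref{BasePoints}, the leading form of $F_4$ is a linear combination of these two with both coefficients nonzero. Such a form has no repeated factor. This proves the claim.

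By the claim and (\ref{Four}), every term on the left side of Proposition \ref{Global} is nonnegative. The curve $R = 0$ meets $F_1 = 0$, necessarily at a base point with $e_p < n_p$. The corresponding term is positive. This contradicts the proposition.

(2) Suppose that $n_p \geq 2$ for every base point $p$, and take $\Lambda = 1$. Theorem \ref{Local} and Proposition \ref{Global} imply that $Q_p = 0$ for all $p$, and that $T_i = \frac{d}{3}I$ for $i = 1,2,3$. Thus, at each base point, two of the leading forms are powers of orthogonal linear forms, and the third has distinct factors. In particular, some line $K$ has multiplicity one. We may assume that $K$ lies in $F_3$.

At a base point $p \in K$, the leading form of $F_3$ is not an $n_p$-th power. Hence $F_1$ and $F_2$ each have a single line through $p$, of multiplicity $n_p$, and the two linear forms are an orthogonal basis of $V_p$. These two lines contribute $n_p$ to $\tr(P_K(T_1 + T_2))$. Every line of $F_1$ or $F_2$ meets $K$ at exactly one base point. Therefore,
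$$
\tfrac{2}{3}d = \tr\bigl(P_K(T_1 + T_2)\bigr) = \sum_{p \in K} n_p = d,
$$
a contradiction.
\end{proof}

\section{The First Characteristic Varieties}

\noindent In this section, we prove Theorems \ref{Main} and \ref{Formula} and give two applications.

\subsection{Admissible Maps Have No Multiple Fibers}

\begin{proposition}
\label{NoMultiple}
Let $f \colon X \to \Sigma$ be an admissible map, where $\Sigma$ is the complement of at least three points in $\P^1$. Then every fiber of $f$ has a component of multiplicity one.
\end{proposition}

\begin{proof}
Write $f = (F:G)$, where $F$ and $G$ are coprime forms of degree $d$. Since $f$ is a morphism, the base points of this pencil lie outside $X$. A member over a point of $\P^1 - \Sigma$ is disjoint from $X$, so it is completely reducible.

Suppose that every member is a union of lines through one point. Then the general fiber of $f$ has $d$ connected components. Hence $d = 1$, and all fibers are reduced.

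Otherwise, Theorem \ref{Pencil} applies. Consider the member over a point of $\Sigma$. It meets $X$, because $f$ is surjective. If it is reduced, there is nothing to prove. If it is not, then it has a component of multiplicity one that is not a line, and this component meets $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $Z$ be a component of $\V_m^1(X)$ of dimension at least two, and let $f \colon X \to \Sigma$ be given by Theorem \ref{Structure}. Then $\Sigma$ has at least three punctures. By Proposition \ref{NoMultiple}, $f$ has no multiple fiber. Thus, $Z = f^*H^1(\Sigma,\C^*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Formula}]
The character $\rho$ has infinite order, so it lies in at most one $\T_W$. If $\rho \in \T_W$, then $\dim H^1(X,\L_\rho) \geq \dim W - 1$ by Theorem \ref{Resonance}.

Conversely, suppose that $m = \dim H^1(X,\L_\rho)$ is positive, and let $Z$ be a component of $\V_m^1(X)$ that contains $\rho$. Every character in a torsion translate of an $r$-dimensional subtorus has rank at most $r$. Hence $\dim Z \geq 2$. By Theorems \ref{Main} and \ref{Resonance}, $Z = \T_W$ for some $W$ with $m \leq \dim W - 1$. The result follows.
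\end{proof}

\subsection{Congruence Covers and Milnor Fibers}
\label{Applications}

\noindent Let $X_N$ be the cover of $X$ that corresponds to the kernel of $\pi \to H_1(X,\Z/N\Z)$.

\begin{corollary}
As $N \to \infty$,
$$
b_1(X_N) = \sum_W (\dim W - 1)\,N^{\dim W} + O(N),
$$
where the sum is taken over the resonance components.
\end{corollary}

\begin{proof}
The number $b_1(X_N)$ is the sum over $m \geq 1$ of the number of $N$-torsion points in $\V_m^1(X)$. This variety is the union of the $\T_W$ with $\dim W > m$ and finitely many translated subtori of dimension at most one. Each of the latter contains at most $N$ such points, and the $\T_W$ have finite pairwise intersections.
\end{proof}

Suppose now that the arrangement consists of $n$ lines in $\P^2$, not all concurrent. For $\zeta^n = 1$, let $\rho_\zeta$ be the character that sends every meridian to $\zeta$. Then $\zeta$ is an eigenvalue of the monodromy on the first cohomology of the Milnor fiber if and only if $\rho_\zeta \in \V_1^1(X)$. Xie, Yu, and Zheng \cite{XYZ} proved that such a $\zeta$ has order at most five. A conjecture of Papadima and Suciu \cite{PS} predicts that order five does not occur. We can exclude it on the components of dimension at least two.

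\begin{corollary}
If $\rho_\zeta$ lies on a component of $\V_1^1(X)$ of dimension at least two, then $\zeta$ has order at most four.
\end{corollary}

\begin{proof}
We may assume that $\zeta \neq 1$. By the proof of Theorem \ref{Main}, $\rho_\zeta = f^*\tau$, where $f \colon X \to \Sigma$ is admissible and $\Sigma$ has $k \geq 3$ punctures. A line that lies in none of the $k$ corresponding members would have trivial monodromy. Thus, these members contain all of the lines, and Theorem \ref{Pencil} applies. By part (2), each of them contains a line of multiplicity one. Hence $\tau$ takes the value $\zeta$ on the loop around each puncture, and $\zeta^k = 1$. A pencil of degree $d > 1$ with irreducible general member has at most four completely reducible members \cite{Yuz}, so $k \leq 4$.
\end{proof}

\section{Relative Malcev Completion}

\noindent In this section, we compute $\Sc_\rho$ for every character of rank at least two.

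\subsection{Basic Properties}

\noindent We use the following facts from \cite{HainCompletions} and \cite{HainTorelli}; see also \cite[Section 5]{Nark}. Let $\rho$ have infinite order. Then $\Sc_\rho$ is the inverse limit of all extensions $G$ of $\G_m$ by a unipotent group that are equipped with a Zariski dense lift $\pi \to G$ of $\rho$. It is a semidirect product $\G_m \ltimes \U_\rho$. The Lie algebra $\uu_\rho$ of $\U_\rho$ satisfies
\begin{equation}
\label{Generators}
H_1(\uu_\rho) \cong \prod_{j \in \Z} H^1(X,\L_{\rho^j})^*,
\end{equation}
where the $j$-th factor has weight $j$. The same facts hold for a punctured curve. In that case, $\uu_\rho$ is free, since the second cohomology of every local system vanishes.

The Lie algebra of the unipotent completion $\pi^{\un}$ is the completed holonomy Lie algebra $\h^\wedge$ \cite{Kohno}. This identification is given by iterated integrals of logarithmic $1$-forms, so it is compatible with morphisms from $X$ to punctured lines. We write $\LL^\wedge(H)$ for the free pronilpotent Lie algebra on $H$. If $W$ is a resonance component, then $\T_W = f^*H^1(\Sigma,\C^*)$ for an admissible map $f$. This map induces the surjection
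$$
\h^\wedge \longrightarrow \LL^\wedge(W^*)
$$
that is dual, on generators, to the inclusion $W \subset A^1$. It depends only on the intersection poset and $W$.

\subsection{The Structure of $\Sc_\rho$}

\noindent Let $\rho$ have rank at least two. There is at most one resonance component $W$ such that $\T_W$ contains a positive power of $\rho$, because two distinct tori $\T_W$ have finite intersection.

\begin{theorem}
\label{Explicit}
If there is no such $W$, then $\Sc_\rho \cong \G_m \times \pi^{\un}$. Otherwise, let $r$ be the least positive integer such that $\rho^r \in \T_W$. Then there is a $\G_m$-equivariant isomorphism
$$
\uu_\rho \, \cong \, \h^\wedge \times_{\LL^\wedge(W^*)} \LL^\wedge\Bigl(W^* \times \prod_{j \neq 0} M_j\Bigr).
$$
Here, $\h^\wedge$ and $W^*$ have weight zero, $M_j$ has dimension $\dim W - 1$ and weight $rj$, and each $M_j$ maps to zero in $\LL^\wedge(W^*)$.
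\end{theorem}

\begin{proof}
We will use the fact that a reductive group acts trivially on a unipotent group if it acts trivially on the abelianization.

Every nonzero power of $\rho$ has rank at least two. In the first case, Theorem \ref{Formula} and (\ref{Generators}) show that $\G_m$ acts trivially on $\U_\rho$. Thus, $\Sc_\rho = \G_m \times \U_\rho$, and $\U_\rho$ is the maximal prounipotent quotient $\pi^{\un}$.

In the second case, all weights in (\ref{Generators}) are divisible by $r$. Hence the subgroup $\mu_r$ of $\G_m$ is central in $\Sc_\rho$, and the universal properties identify $\Sc_\rho/\mu_r$ with $\Sc_{\rho^r}$. We may therefore assume that $r = 1$. Write $\rho = f^*\tau$, where $f \colon X \to \Sigma$ is the admissible map attached to $W$. Set $\Gamma = \pi_1(\Sigma)$, and let $\Sc_\tau$ be its completion relative to $\tau$. We claim that
\begin{equation}
\label{FiberProduct}
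\Sc_\rho \cong \pi^{\un} \times_{\Gamma^{\un}} \Sc_\tau.
\end{equation}

Let $N$ be the kernel of the surjection $\pi \to \Gamma$. By Proposition \ref{NoMultiple}, every fiber of $f$ contains a point at which $f$ is smooth. Hence $N$ is the image of the fundamental group of a general fiber $C$ \cite[Lemma 1.5]{Nori}. Over a Zariski open subset of $\P^1$, the map $f$ is a fibration. The fundamental group of this subset is generated by loops around the punctures, and these act quasi-unipotently on $H_1(C,\C)$ by the monodromy theorem \cite[Expos\'e I]{SGA7}. It follows that every one-dimensional subquotient of the $\Gamma$-module $H_1(N,\C)$ is a character of finite order.

Since $\Gamma$ is free, we may write $\pi = N \rtimes \Gamma$. Let $\theta \colon \pi \to G$ be a Zariski dense lift of $\rho$ to an extension of $\G_m$ by a unipotent group. Let $U$ and $H$ be the Zariski closures of $\theta(N)$ and $\theta(\Gamma)$. Then $U$ is unipotent and normal, and $H$ is a semidirect product of $\G_m$ and a unipotent group. The abelianization of $U$ is a quotient of $H_1(N,\C)$, and its composition factors are powers of $\tau$. Since $\tau$ has infinite order, they are all trivial. Thus, the torus $\G_m \subset H$ centralizes $U$, and $H$ acts on $U$ through its maximal unipotent quotient $H'$. Consequently, $\theta$ lifts to
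$$
U \rtimes H = (U \rtimes H') \times_{H'} H.
$$
The group $U \rtimes H'$ is unipotent, so $\theta$ factors through the right side of (\ref{FiberProduct}). The image of $\pi$ in that group is Zariski dense, since $\Gamma$ is dense in $\Sc_\tau$ and $N$ is dense in the kernel of $\pi^{\un} \to \Gamma^{\un}$. This proves (\ref{FiberProduct}).

The free group $\Gamma$ has rank $\dim W$. Thus, $H^1(\Sigma,\L_{\tau^j})$ has dimension $\dim W - 1$ for $j \neq 0$, and $\uu_\tau$ is free on $W^* \times \prod_{j \neq 0} M_j$. Choose the generators of weight zero to be lifts of the standard generators of $\LL^\wedge(W^*)$. The generators of nonzero weight map to zero. The result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Malcev}]
The data in Theorem \ref{Explicit} depend only on the intersection poset and on $\rho$. The characters of rank at most one lie in countably many translated subtori of dimension at most one, which gives the last assertion.
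\end{proof}

\begin{thebibliography}{99}

\bibitem{Arapura} D. Arapura, {\em Geometry of cohomology support loci for local systems I}, J. Algebraic Geom. {\bf 6} (1997), 563--597.

\bibitem{ACM} E. Artal Bartolo, J. I. Cogolludo-Agust\'in, and D. Matei, {\em Characteristic varieties of quasi-projective manifolds and orbifolds}, Geom. Topol. {\bf 17} (2013), 273--309.

\bibitem{Barthe} F. Barthe, {\em On a reverse form of the Brascamp-Lieb inequality}, Invent. Math. {\bf 134} (1998), 335--361.

\bibitem{dBP} M. de Borbon and D. Panov, {\em The Hirzebruch quadratic form of a hyperplane arrangement and flat logarithmic connections}, preprint.

\bibitem{Cohen} D. C. Cohen, {\em Triples of arrangements and local systems}, Proc. Amer. Math. Soc. {\bf 130} (2002), 3025--3031.

\bibitem{CS} D. C. Cohen and A. I. Suciu, {\em Characteristic varieties of arrangements}, Math. Proc. Cambridge Philos. Soc. {\bf 127} (1999), 33--53.

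\bibitem{Dimca1} A. Dimca, {\em Characteristic varieties and constructible sheaves}, Rend. Lincei Mat. Appl. {\bf 18} (2007), 365--389.

\bibitem{Dimca2} A. Dimca, {\em Pencils of plane curves and characteristic varieties}, Arrangements, Local Systems and Singularities, Progr. Math. 283, Birkh\"auser, 2010, 59--82.

\bibitem{DH} Z. Dvir and G. Hu, {\em Sylvester-Gallai for arrangements of subspaces}, Discrete Comput. Geom. {\bf 56} (2016), 940--965.

\bibitem{FY} M. Falk and S. Yuzvinsky, {\em Multinets, resonance varieties, and pencils of plane curves}, Compos. Math. {\bf 143} (2007), 1069--1088.

\bibitem{GVL} G. H. Golub and C. F. Van Loan, {\em Matrix Computations}, third edition, Johns Hopkins University Press, 1996.

\bibitem{SGA7} A. Grothendieck et al., {\em Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I)}, Lecture Notes in Math. 288, Springer, 1972.

\bibitem{HainCompletions} R. Hain, {\em Completions of mapping class groups and the cycle $C - C^-$}, Contemp. Math. {\bf 150} (1993), 75--105.

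\bibitem{HainTorelli} R. Hain, {\em Infinitesimal presentations of the Torelli groups}, J. Amer. Math. Soc. {\bf 10} (1997), 597--651.

\bibitem{KN} G. Kempf and L. Ness, {\em The length of vectors in representation spaces}, Algebraic Geometry (Copenhagen, 1978), Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem{Kohno} T. Kohno, {\em On the holonomy Lie algebra and the nilpotent completion of the fundamental group of the complement of hypersurfaces}, Nagoya Math. J. {\bf 92} (1983), 21--37.

\bibitem{LY} A. Libgober and S. Yuzvinsky, {\em Cohomology of the Orlik-Solomon algebras and local systems}, Compositio Math. {\bf 121} (2000), 337--361.

\bibitem{Macinic} D. A. M\u{a}cinic, {\em A survey of combinatorial aspects in the topology of complex hyperplane arrangements}, arXiv:0811.2156.

\bibitem{Nark} A. J. Narkawicz, {\em Cohomology jumping loci and relative Malcev completion}, arXiv:0804.4164.

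\bibitem{Nori} M. V. Nori, {\em Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. {\bf 16} (1983), 305--344.

\bibitem{PS} S. Papadima and A. I. Suciu, {\em The Milnor fibration of a hyperplane arrangement: from modular resonance to algebraic monodromy}, Proc. London Math. Soc. {\bf 114} (2017), 961--1004.

\bibitem{PY} J. V. Pereira and S. Yuzvinsky, {\em Completely reducible hypersurfaces in a pencil}, Adv. Math. {\bf 219} (2008), 672--688.

\bibitem{Suciu} A. I. Suciu, {\em Translated tori in the characteristic varieties of complex hyperplane arrangements}, Topology Appl. {\bf 118} (2002), 209--223.

\bibitem{Suciu26} A. I. Suciu, {\em Profinite completions and cohomology jump loci}, arXiv:2609.38675.

\bibitem{XYZ} B. Xie, C. Yu, and Z. Zheng, {\em Monodromy eigenvalues of Milnor fibers for line arrangements}, arXiv:2609.06416.

\bibitem{Yuz} S. Yuzvinsky, {\em A new bound on the number of special fibers in a pencil of curves}, Proc. Amer. Math. Soc. {\bf 137} (2009), 1641--1648.

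\end{thebibliography}

\end{document}
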